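\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Open problem}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

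\title[Navier--Stokes with a normal boundary control]{Small-time controllability of the Navier--Stokes system with a normal boundary control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q30, 76D55, 93B05, 93C20}
\keywords{Navier--Stokes, small-time controllability, normal boundary control, power series expansion, boundary layer}

\begin{document}

\begin{abstract}
We consider the incompressible Navier--Stokes system in dimension two or three, controlled by blowing and suction only: the normal velocity is prescribed on part of the wall and the tangential velocity vanishes everywhere. In a disc, a ball or a periodic channel, the linearized system has infinitely many uncontrollable modes. For the channel, Chowdhury and Ervedoza \cite{CE} showed that the nonlinear term gives stabilization at any exponential rate.

We prove that the system is locally exactly controllable to smooth trajectories in any time, in every smooth bounded domain and from any open part of the wall. We also obtain local null controllability in the channel. If the whole boundary of a bounded domain is used, every state of finite energy can be brought to rest in any time. The proof involves a high-frequency expansion of the quadratic term, similar to those by which Coron, Koenig and Nguyen \cite{CKN} and Niu and Xiang \cite{NX} found obstructions for the KdV equation. Here the first surviving coefficient has no fixed sign, and it acts as a tangential control.
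\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article deals with the \emph{small-time controllability} of a viscous fluid by blowing and suction through the wall. Let $\Omega\subset\R^N$, $N\in\{2,3\}$, be a bounded connected open set with $C^\infty$ boundary and outer normal $n$. Let $\Gamma$ be a nonempty open subset of $\p\Omega$. We study
\begin{equation}\label{NS}
\left\{
\begin{array}{ll}
\p_ty-\Delta y+(y\cdot\nabla)y+\nabla p=F,\quad \Div y=0,&\text{in }(0,T)\times\Omega,\\
y=g\,n,&\text{on }(0,T)\times\p\Omega,\\
y(0,\cdot)=y_0,&\text{in }\Omega.
\end{array}\right.
\end{equation}
The force $F$ is given. The control is the scalar function $g$, which is supported in $\Gamma$ and satisfies $\int_{\p\Omega}g=0$ at each time. As usual, $H$ and $V$ are the closures in $L^2$ and $H^1$ of the divergence-free fields in $C_c^\infty(\Omega)$.

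\subsection{An open problem}

When all the components of the boundary velocity are controlled, the theory is well developed. Local exact controllability to trajectories is due to Imanuvilov \cite{Ima} and to Fern\'andez-Cara, Guerrero, Imanuvilov and Puel \cite{FCGIP}. With control on the whole boundary, global results in small time follow from the works of Coron and Fursikov \cite{CF} and of Fursikov and Imanuvilov \cite{FI}. For forces acting inside the domain, Coron and Lissy \cite{CL} showed that one component suffices for local null controllability.

A normal boundary control behaves differently. If $(\theta,\pi)$ solves the adjoint Stokes system, such a control only sees the boundary values of the pressure $\pi$, up to a constant. In the unit disc, the solutions
\[
\theta=e^{\lambda t}J_1(\sqrt\lambda\,|x|)\,\frac{x^\perp}{|x|},\qquad \pi=0,\qquad J_1(\sqrt\lambda)=0,
\]
are therefore invisible. So the linearized system has an unreachable subspace of infinite dimension, even if $\Gamma=\p\Omega$. Rotating flows in a ball and shear flows in a periodic channel play the same role. Lions and Zuazua \cite{LZ} and Osses and Puel \cite{OP} studied the corresponding unique continuation problem, whose answer depends on the domain. In the channel, Chowdhury, Mitra and Renardy \cite{CMR} proved null controllability of the nonzero Fourier modes of the linearized system. This leaves the following question.

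\begin{question}
Is the nonlinear system \eqref{NS} locally null controllable, in particular when its linearization is not even approximately controllable?
\end{question}

The closest result known to us is that of Chowdhury and Ervedoza \cite{CE}, for the two-dimensional channel with control on the whole upper wall. They used the \emph{power series expansion} introduced by Coron and Cr\'epeau \cite{CC04} for the KdV equation. The quadratic term allows them to move any finite number of shear modes, and so to reach any prescribed exponential decay rate. This does not bring the fluid to rest in finite time.

The KdV equation also shows that the answer could have been negative. Coron, Koenig and Nguyen \cite{CKN} expanded the quadratic term at high frequency. For a class of critical lengths, they found that its leading coefficient forces a drift in one direction, which prevents small-time local controllability. For the other critical lengths this coefficient vanishes. Niu and Xiang \cite{NX} carried the expansion further, and for every such length with an oscillating unreachable mode they found a nonzero coefficient at a higher order, and again a trapping direction.\footnote{Zhuo and Liu \cite{ZL} have since obtained the obstruction for $L^2$ controls at all critical lengths. Their work also disproves the positive statement of \cite{CC04} for lengths in $2\pi\mathbb N^*$. No result on KdV is used in our proofs.}

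\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
Boundary control & Small data & Large data, $\Gamma=\p\Omega$\\
\hline
All components & \cite{Ima,FCGIP} & \cite{CF,FI}\\
\hline
Normal, earlier work & Stabilization in a channel \cite{CE} & Unknown\\
\hline
Normal, this article & Main Theorem, Theorem \ref{thm:channel} & Theorem \ref{thm:global}\\
\hline
\end{tabular}
\vspace{2mm}
\caption{Results for the nonlinear system.}
\end{table}

\subsection{Statement of the result}

We answer the question positively, with no geometric condition. Solutions are understood in the sense of Section \ref{sec:wp}, where they are unique.

\begin{maintheorem}
Let $T>0$ and $m\in\mathbb N$. Let $\bar y\in C^\infty([0,T]\times\overline\Omega)$ solve the first line of \eqref{NS} and vanish on $\p\Omega$. There exist $\delta,C>0$ with the following property. For every $y_0\in V$ with $\|y_0-\bar y(0)\|_{H^1}\le\delta$, there is a control $g\in C^m([0,T]\times\p\Omega)$, supported in $\Gamma$ and smooth for $t<T$, such that
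\[
\|g\|_{C^m}\le C\|y_0-\bar y(0)\|_{H^1}^{1/4},
\]
the solution of \eqref{NS} exists on $[0,T)$, and it extends to an element of $C([0,T];L^4(\Omega))$ with
\[
y(T,\cdot)=\bar y(T,\cdot).
\]
\end{maintheorem}

If the whole wall is permeable, no smallness is needed.

\begin{theorem}\label{thm:global}
Let $\Gamma=\p\Omega$, $F=0$, $T>0$, $m\in\mathbb N$ and $y_0\in H$. There exist $t_0\in(0,T)$, a control $g\in C^m([0,T]\times\p\Omega)$ vanishing for $t\le t_0$, and a solution $y$ of \eqref{NS} with $y(T,\cdot)=0$. It is a Leray solution on $[0,t_0]$, and on $[t_0,T]$ it is a solution as in the Main Theorem.
\end{theorem}

The setting of \cite{CMR,CE} is covered too. Let $\T=\R/2\pi\Z$.

\begin{theorem}\label{thm:channel}
The Main Theorem also holds for $\Omega=\T\times(0,1)$ with periodic pressure, $\Gamma=\T\times\{1\}$, $F=0$ and $\bar y=0$.
\end{theorem}

\begin{remark}
We do not treat small-time global controllability from a proper part of a no-slip wall. This is the problem of J.-L. Lions, discussed in \cite{CMS}. However, Proposition \ref{prop:transfer} shows that on any $\Gamma$ smooth normal controls and smooth general Dirichlet controls have reachable sets with the same closure.
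\end{remark}

\subsection{Strategy of the proof}

\subsubsection{The first surviving coefficient}
Following \cite{CKN,NX}, we look at the quadratic term at high frequency. For KdV, one writes a high-frequency boundary response as a sum of exponentials, tests the quadratic term against an adjoint state, and expands past the orders that cancel. In \cite{NX}, the first surviving coefficient is proportional to a boundary trace of the adjoint state.

Here we consider a wave $z$ of blowing and suction, with amplitude $\alpha$ and wave number $k$, travelling along a tangent direction $e$. The quadratic term has size $k$ in a layer of width $1/k$. Its contribution of order one vanishes, and the next order gives
\begin{equation}\label{Qintro}
Q(\theta;z):=-\iint (z\cdot\nabla)z\cdot\theta=\frac\gamma k\int\!\!\int_{\p\Omega}\alpha^2\,e\cdot\p_\nu\theta+O(k^{-2}),\qquad\gamma>0,
\end{equation}
where $\nu=-n$. For KdV, the sign of the analogous coefficient is imposed. Here we may replace $e$ by $-e$. Moreover, $e\cdot\p_\nu\theta$ is exactly the observation that normal controls miss.

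\subsubsection{From a coefficient to a control}
Formula \eqref{Qintro} says that a wave of amplitude $k^{1/2}\alpha$ acts as the tangential datum $\gamma\alpha^2e$. The phenomenon is known in fluid mechanics as steady streaming \cite{Ray}; for travelling waves of blowing and suction, see \cite{MKSK,HF}. The use of averaged quadratic terms as new controls goes back, for fluids, to Agrachev and Sarychev \cite{AS}. We construct the layer on a curved wall and show that it replaces any tangential datum, with an error that is a negative power of $k$. As in Hopf's lifting argument, Hardy's inequality controls the interaction with the rest of the flow.

\subsubsection{Exact controllability}
We never invert the linearized system with normal controls. We take a null control with all components, whose cost in time $\tau$ is at most $e^{C/\tau^4}$, and replace its tangential part by waves. For a state at distance $\eps$ from the trajectory, we let $k$ be a small negative power of $\eps$. The distance then drops to $\eps^{1+\beta}$, and this gain beats the cost on a summable sequence of time intervals. Time iterations of this type originate in \cite{LR}; see also \cite{Mar}. Beauchard and Marbach \cite{BM} used one to recover infinitely many directions from a quadratic term in a class of scalar-input parabolic equations.

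\subsection{Organization of the article}
Section \ref{sec:waves} constructs the waves. Section \ref{sec:prep} collects the facts on well-posedness and on the linearized system that we need. In Section \ref{sec:replace} we replace tangential controls by normal ones. The theorems are proved in Section \ref{sec:proofs}, and the appendix contains a linear estimate for the channel.

\section{Travelling waves on the wall}\label{sec:waves}

\subsection{Profiles on a flat wall}
The fast variables are $\vt\in\T$ along the wall and $Z\ge0$ across it. Let $\E$ be the space of finite sums of functions $\Re\big(P(Z)e^{i\ell\vt-\kappa Z}\big)$, with $P$ a polynomial, $\ell\in\Z$ and $\Re\kappa\ge1$. It is stable under products, derivatives, multiplication by $Z$ and integration from $Z$ to $\infty$. Its elements are $O(e^{-Z/2})$. We fix
\[
\lambda=\frac{5+3i}{4},\qquad\sigma=\frac{15}{8},\qquad\gamma=\frac{7}{255},
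\]
so that $\lambda^2=1+i\sigma$. In the next lemma, $\nabla$ and $\Delta$ act in $(\vt,Z)$.

\begin{lemma}\label{lem:profile}
There exist $\psi_1,\psi_2,P_1,P_2\in\E$ such that the fields $U_j=(\p_Z\psi_j,-\p_\vt\psi_j)$ satisfy
\begin{align}
(\sigma\p_\vt-\Delta)U_1+\nabla P_1&=0,&\p_Z\psi_1|_{Z=0}&=0,\label{prof1}\\
(\sigma\p_\vt-\Delta)U_2+\nabla P_2&=-(U_1\cdot\nabla)U_1,&\p_Z\psi_2|_{Z=0}&=-\gamma.\label{prof2}
\end{align}
The functions $\psi_1$ and $P_1$ contain only the harmonics $e^{\pm i\vt}$.
\end{lemma}

\begin{proof}
Take
\[
\psi_1=\Re\big(e^{i\vt}\varphi(Z)\big),\qquad\varphi(Z)=e^{-Z}-\lambda^{-1}e^{-\lambda Z},\qquad P_1=\sigma\Re e^{i\vt-Z}.
\]
The function $e^{i\vt-\lambda Z}$ is annihilated by $\sigma\p_\vt-\Delta$. The velocity associated with $e^{i\vt-Z}$ is the harmonic gradient $\nabla(ie^{i\vt-Z})$. Since $\varphi'(0)=0$, this gives \eqref{prof1}.

The source $-\Div(U_1\otimes U_1)$ in \eqref{prof2} contains the harmonics $0$ and $\pm2$. For the harmonic $2$, the curl of the equation reads
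\[
(2i\sigma+4-\p_Z^2)(\p_Z^2-4)\varphi_2=G,
\]
where $G$ is a sum of exponentials $e^{-\kappa Z}$ with $\Re\kappa\ge2$. We take a solution made of the same exponentials, with polynomial coefficients, and add a multiple of $e^{-2Z}$ so that $\varphi_2'(0)=0$. The pressure is obtained from the first component of the equation by dividing by $2i$.

For the harmonic $0$, write $U_1=(U^e,U^\nu)$ and let $\langle\cdot\rangle$ be the mean in $\vt$. The second component is balanced by the pressure $-\langle(U^\nu)^2\rangle$. The first component asks for a velocity $(u(Z),0)$ with $u''=S'$, where
\[
S=\langle U^eU^\nu\rangle=-\tfrac12\Im(\varphi'\bar\varphi).
\]
We take $u=-\int_Z^\infty S$, with stream function $-\int_Z^\infty u$. It remains to compute $u(0)$. We have
\[
\int_0^\infty\varphi'\bar\varphi\,dZ=-\frac12+\frac1{\bar\lambda(1+\bar\lambda)}+\frac1{1+\lambda}-\frac1{\bar\lambda(\lambda+\bar\lambda)}.
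\]
The imaginary part equals $\big(\frac6{17}-\frac2{15}\big)-\frac2{15}-\frac{12}{85}=-\frac{14}{255}$. Hence
\begin{equation}\label{gamma}
\int_0^\infty S\,dZ=\gamma,
\end{equation}
and $u(0)=-\gamma$.
\end{proof}

\subsection{Waves on a curved wall}
Let $\rho$ be the distance to $\p\Omega$ and $\nu=\nabla\rho$. Functions and fields given on $\p\Omega$ are extended to a fixed collar as constants along the normals. If $N=2$, we view planar fields as fields in $\R^3$ that do not depend on $x_3$.

\begin{definition}
A \emph{phase} on an open set $\Gamma'\subset\p\Omega$ is a smooth function $\phi$ whose gradient $e$ has unit length on $\Gamma'$, together with a smooth function $\chi$ such that, on $\Gamma'$,
\[
\nabla\chi\ne0,\qquad\nu\times\nabla\chi=|\nabla\chi|\,e.
\]
For $N=3$, $\chi$ is a function on $\Gamma'$. For $N=2$, we take $\chi=\pm x_3$. We call $e$ the direction of the phase and set $\mu=1/|\nabla\chi|$ on $\Gamma'$.
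\end{definition}

Near any point of $\p\Omega$ there are $N-1$ phases whose directions form a tangent basis. For $N=2$, use the arc length. For $N=3$, use geodesic polar coordinates centred at two nearby points. If $(\phi,\chi)$ is a phase, so is $(-\phi,-\chi)$.

For $k\ge1$, $\psi\in\E$ and a smooth function $a(t,x)$ supported in the part of the collar above $\Gamma'$, put
\[
[\psi]=\psi(k\phi+\sigma k^2t,k\rho),\qquad\W(a,\psi)=k^{-1}\nabla\big(\mu a[\psi]\big)\times\nabla\chi.
\]
Let $\alpha\in C_c^\infty(\R\times\Gamma')$. We multiply its extension by a fixed cutoff in $\rho$, equal to $1$ near $0$, and define
\begin{equation}\label{defz}
z_1=k^{1/2}\W(\alpha,\psi_1),\qquad z_2=\W(\alpha^2,\psi_2).
\end{equation}
The corresponding residuals are
\begin{align*}
f_1&=(\p_t-\Delta)z_1+\nabla\big(k^{3/2}\alpha[P_1]\big),\\
f_2&=(\p_t-\Delta)z_2+\nabla\big(k\alpha^2[P_2]\big)+(z_1\cdot\nabla)z_1.
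\end{align*}

\begin{proposition}\label{prop:wave}
The fields $z_1,z_2$ are smooth and divergence free, and their traces are supported in $\supp\alpha$.
\begin{enumerate}
\item The tangential traces of $z_1$ and $z_2$ are $0$ and $-\gamma\alpha^2e$.
\item With $C$ independent of $k$ and $\alpha$,
\begin{align*}
|z_1|+k^{-1}|\nabla z_1|+k^{-1}|f_1|&\le C\|\alpha\|_{C^3}\,k^{1/2}e^{-k\rho/2},\\
|z_2|+k^{-1}|\nabla z_2|+k^{-1}|f_2|&\le C\|\alpha\|_{C^3}^2\,e^{-k\rho/2}.
\end{align*}
\item Each of $z_1$, $\nabla z_1$, $f_1$ has the form $\Re(e^{i\sigma k^2t}G)$, where $\p_t^jG$ obeys the corresponding bound in (2) with $\|\alpha\|_{C^{3+j}}$ in place of $\|\alpha\|_{C^3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
A cross product of two gradients is divergence free. On the wall, the normal part of $\nabla(\mu a[\psi])$ is $k\mu a[\p_Z\psi]\nu$, for $a=\alpha$ or $\alpha^2$. The cross product of its tangential part with $\nabla\chi$ is normal. So the tangential trace of $\W(a,\psi)$ is exactly $a[\p_Z\psi]e$, and (1) follows from Lemma \ref{lem:profile}.

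Call a \emph{term} a product $b(x)a'(t,x)[\psi]$, where $b$ is smooth and independent of $k$ and $\alpha$, $\psi\in\E$, and $a'$ is a derivative of $\alpha$ or a product of two such derivatives. Write $\mathcal O(k^j)$ for a finite sum of terms multiplied by powers $k^i$ with $i\le j$. In the collar we have $\nabla\phi=e+O(\rho)$ and $e\cdot\nu=0$. Moreover, $\rho[\psi]=k^{-1}[Z\psi]$. Therefore derivatives act on a term by
\[
\p_t=\sigma k^2\p_\vt+\mathcal O(1),\qquad\nabla=k(e\,\p_\vt+\nu\,\p_Z)+\mathcal O(1),\qquad\Delta=k^2(\p_\vt^2+\p_Z^2)+\mathcal O(k).
\]
On the wall, $\mu\,\nu\times\nabla\chi=e$ and $\mu\,e\times\nabla\chi=-\nu$. It follows that
\begin{equation}\label{lead}
\W(a,\psi)=a\big([\p_Z\psi]\,e-[\p_\vt\psi]\,\nu\big)+\mathcal O(k^{-1}).
\end{equation}
In the frame $(e,\nu)$, the coefficient of $k^{5/2}$ in $f_1$ is $\alpha$ times the left side of \eqref{prof1}. The coefficient of $k^2$ in $f_2$ is $\alpha^2$ times the difference of the two sides of \eqref{prof2}. Both vanish, so $f_1=\mathcal O(k^{3/2})$ and $f_2=\mathcal O(k)$. At most three derivatives of $\alpha$ occur, which proves (2).

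Finally, $\psi_1$ and $P_1$ contain only the harmonics $e^{\pm i\vt}$. After the factor $e^{i\sigma k^2t}$ is removed, time enters only through $\alpha$. This proves (3).
\end{proof}

\subsection{Expansion of the quadratic term}
The constant $\gamma$ in \eqref{prof2} is the coefficient announced in the introduction.

\begin{corollary}
Let $\theta$ be smooth, divergence free and zero on $\p\Omega$. Then \eqref{Qintro} holds for $z=\W(\alpha,\psi_1)$.
\end{corollary}

\begin{proof}
Since $\theta$ vanishes on the wall, $Q(\theta;z)=\iint z\cdot(z\cdot\nabla)\theta$. On the wall, the tangential derivatives of $\theta$ vanish, and so does $\nu\cdot\p_\nu\theta$. By \eqref{lead}, the integrand is
\[
\alpha^2[U^eU^\nu]\,e\cdot\p_\nu\theta|_{\p\Omega}+O(k^{-1}e^{-k\rho/2}).
\]
The second harmonic contributes $O(k^{-3})$, by an integration by parts in time. The mean is integrated across the layer by \eqref{gamma}.
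\end{proof}

Every tangential field is a sum of such coefficients.

\begin{lemma}\label{lem:decomp}
Let $\Gamma_1\subset\Gamma$ be compact. There are finitely many phases, defined on subsets $\Gamma'_j$ of $\Gamma$ and with directions $e_j$, $1\le j\le J$, with the following property. Let $h$ be a smooth field supported in $\R\times\Gamma_1$. Let $\xi\in C_c^\infty(\R)$ equal $1$ on its time support, and let $\eps>0$. Then the tangential part of $h$ is
\[
h_{\tan}=\gamma\sum_{j=1}^J\alpha_j^2e_j,\qquad\|\alpha_j\|_{C^r}\le C_r\big(\eps^{1/2}\|\xi\|_{C^r}+\eps^{-1/2}\|h\|_{C^r}\big)\quad(r\in\mathbb N),
\]
where $\alpha_j$ is smooth with compact support in $\supp\xi\times\Gamma'_j$.
\end{lemma}

\begin{proof}
Choose smooth $\zeta_i$ with $\sum\zeta_i^2=1$ on $\Gamma_1$, each supported in a subset of $\Gamma$ that carries a tangent basis $(e_{il})_l$ of phase directions. Let $(e_{il}^*)_l$ be the dual tangent basis. To the direction $\pm e_{il}$ we give the amplitude
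\[
\alpha_{il}^\pm=(4\gamma)^{-1/2}\zeta_i\big(\eps^{1/2}\xi\pm\eps^{-1/2}e_{il}^*\cdot h\big).
\]
Then $\gamma\big((\alpha_{il}^+)^2-(\alpha_{il}^-)^2\big)=\zeta_i^2\,e_{il}^*\cdot h$, and we sum over $i$ and $l$.
\end{proof}

\section{Some preparations for the proof}\label{sec:prep}

\subsection{Well-posedness}\label{sec:wp}
We refer to \cite{Sohr,Tem} for the classical facts used here. Let $A$ be the Stokes operator and $V_s=D(A^{s/2})$, $s\in\R$, with norm $\|\cdot\|_s$. Thus $V_0=H$, $V_1=V$, and $V_s\subset H^s(\Omega)$ for $0\le s\le2$. In particular, $V_{3/4}\subset L^4(\Omega)$. Hardy's inequality and interpolation between $H$ and $V$ give
\begin{equation}\label{hardy}
\|\rho^{-3/4}w\|_{L^2}\le C\|w\|_{3/4}.
\end{equation}
Vector fields are regarded as linear forms on $V$, so that gradients disappear. We set
\[
\B(a,b)=\Div(a\otimes b+b\otimes a),\qquad\|\B(a,b)\|_{-1}\le2\big\||a|\,|b|\big\|_{L^2}\le2\|a\|_{L^4}\|b\|_{L^4}.
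\]

Let $I=[t_0,t_1]\subset[0,T]$ and $X=C(I;V_{3/4})$. A smooth boundary datum $h$ with zero flux has a smooth divergence-free lifting $\mathbf h$. Solving the stationary Stokes problem gives one with $\|\mathbf h\|_{C^r}\le C_r\|h\|_{C^{r+2}}$. We say that $y$ is a \emph{solution with boundary datum $h$} if $y-\mathbf h\in X$ and the equation holds when tested against smooth elements of $V$. This notion does not depend on the lifting.

\begin{lemma}\label{lem:stab}
Let $K>0$, and let $b\in C(I;L^4)$ satisfy $\|\B(b(t),w)\|_{-1}\le K\|w\|_{3/4}$ for all $t$ and $w$. For $\iota\in\{0,1\}$, consider
\[
\p_tr+Ar+\B(b,r)+\tfrac\iota2\B(r,r)=f,\qquad r(t_0)=r_0,
\]
and put $d=\|r_0\|_{3/4}+\|f\|_{L^{32}(I;V_{-9/8})}$. There is a constant $C_K=C(K,T,\Omega)$ such that, if $\iota=0$ or $d\le1/C_K$, the problem has a unique solution in $X$, and $\|r\|_X\le C_Kd$.
\end{lemma}

\begin{proof}
The norm of $e^{-tA}$ from $V_{-1}$ to $V_{3/4}$ is $O(t^{-7/8})$. From $V_{-9/8}$ to $V_{3/4}$ it is $O(t^{-15/16})$, and this function lies in $L^{32/31}(0,T)$. For $\iota=0$, we solve Duhamel's formula by contraction on intervals whose length depends only on $K$. For $\iota=1$, we use the linear result and $\|\B(r,r')\|_{-1}\le C\|r\|_{3/4}\|r'\|_{3/4}$ to run a contraction in a ball. The difference of two solutions solves a linear problem of the same type, which gives uniqueness.
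\end{proof}

In particular, solutions with a given initial state and boundary datum are unique. The space $V_{-9/8}$ is chosen so that the residuals of Proposition \ref{prop:wave} are small in it.

\begin{lemma}\label{lem:layer}
If $k\ge1$ and $|f(x)|\le e^{-k\rho(x)/2}$, then
\[
\|f\|_{-1}\le Ck^{-3/2},\qquad\|f\|_{-9/8}\le Ck^{-3/2-1/16},\qquad\|\B(f,w)\|_{-1}\le Ck^{-3/4}\|w\|_{3/4}.
\]
\end{lemma}

\begin{proof}
Integrate $\nabla w$ along the normals. For small $s$, the $L^1$ norm of $w$ on $\{\rho=s\}$ is at most $Cs^{1/2}\|w\|_1$. By the trace theorem applied to $\nabla w$, it is also at most $Cs\|w\|_2$. Outside the collar, $f$ is exponentially small. Hence $\|f\|_{-1}\le Ck^{-3/2}$ and $\|f\|_{-2}\le Ck^{-2}$, and the second bound follows by interpolation. The third follows from \eqref{hardy}, since $\rho^{3/4}|f|\le Ck^{-3/4}$.
\end{proof}

\subsection{Controls of the linearized system}
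From now on, $\bar y$ is as in the Main Theorem and $\tau=t_1-t_0>0$. Constants may depend on $\Omega$, $\Gamma$, $T$ and $\bar y$, but not on $I$. The linearized system is
\begin{equation}\label{lin}
\p_tw-\Delta w+\B(\bar y,w)+\nabla q=0,\quad\Div w=0,\quad w|_{\p\Omega}=h,\quad w(t_0)=w_0.
\end{equation}
Its adjoint is
\begin{equation}\label{adj}
-\p_t\theta-\Delta\theta-(\nabla\theta+\nabla\theta^T)\bar y+\nabla\pi=0,\quad\Div\theta=0,\quad\theta|_{\p\Omega}=0,\quad\theta(t_1)=\theta_1,
\end{equation}
with $\theta_1\in V$ and $\pi$ of zero mean. Integration by parts gives
\begin{equation}\label{dual}
\langle w(t_1),\theta_1\rangle=\langle w_0,\theta(t_0)\rangle-\int_I\int_{\p\Omega}h\cdot(\p_n\theta-\pi n).
\end{equation}

We also use parabolic smoothing. For every $r$ there are $C_r,c_r$ such that
\begin{equation}\label{smooth}
\|(\theta,\pi)\|_{C^r([t_0,t_0+3\tau/4]\times\overline\Omega)}\le C_r\tau^{-c_r}\|\theta_1\|_{-3/4}.
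\end{equation}
Indeed, the homogeneous forward evolution maps $H$ to $V_{3/4}$ in time $s$ with norm $O(s^{-3/8})$. By duality, $\|\theta(t_1-\tau/8)\|_0\le C\tau^{-3/8}\|\theta_1\|_{-3/4}$. One then applies the regularity theory of the Stokes system to $\theta$ multiplied by finitely many nested cutoffs in time. Each cutoff costs a power of $\tau^{-1}$.

The only control result that we need for bounded domains is the following.

\begin{theorem}[\cite{FCGIP}]\label{thm:cost}
Let $\widetilde\Omega\subset\R^N$ be smooth, bounded and connected, and let $\omega\subset\widetilde\Omega$ be open and nonempty. Let $b\in W^{1,\infty}((0,T)\times\widetilde\Omega)$ be divergence free and vanish on $\p\widetilde\Omega$. There is $C>0$ such that, for every subinterval of $[0,T]$ of length $\tau$ and every $W_0\in H(\widetilde\Omega)$, some control $v$ with $\|v\|_{L^2}\le e^{C/\tau^4}\|W_0\|_{L^2}$ steers
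\[
\p_tW-\Delta W+\B(b,W)+\nabla P=v\mathbf 1_\omega,\qquad\Div W=0,\qquad W|_{\p\widetilde\Omega}=0,
\]
from $W_0$ to $0$ on that subinterval.
\end{theorem}

This is the dual form of the Carleman inequality \cite[Theorem 1]{FCGIP}, with the parameter $\lambda$ of that paper fixed and $s$ a multiple of $\tau^4+\tau^8$. For $b=0$, the sharper cost $e^{C/\tau}$ is proved in \cite{CSL}. Any fixed power of $1/\tau$ in the exponent would serve our purpose.

\begin{lemma}\label{lem:lin}
There are a compact set $\Gamma_1\subset\Gamma$ and constants $c,C>0$ with the following property. For $w_0\in V_{3/4}$ and $0<\eta\le c\tau$, there is a smooth datum $h$ with zero flux, supported in $[t_0+\tau/8,t_0+5\tau/8]\times\Gamma_1$, such that the solution of \eqref{lin} satisfies
\[
\|w(t_1)\|_{3/4}\le e^{C/\tau^4}\eta\,\|w_0\|_{3/4},\qquad\|h\|_{C^r}\le C_re^{C/\tau^4}\eta^{-r-N}\|w_0\|_{3/4}\quad(r\in\mathbb N).
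\]
\end{lemma}

\begin{proof}
\emph{Step 1: an exact control in $L^2$.}
Take a small patch $\Gamma_0$ and a compact neighbourhood $\Gamma_1$ of its closure, contained in $\Gamma$ and in one chart. Push $\Gamma_0$ outwards to get a smooth domain $\widetilde\Omega\supset\Omega$ such that $\p\Omega\setminus\Gamma_0\subset\p\widetilde\Omega$ and $\omega=\widetilde\Omega\setminus\overline\Omega\neq\emptyset$.

Let \eqref{lin} evolve with $h=0$ until $t_0+\tau/4$. Extend the resulting state and $\bar y$ by zero to $\widetilde\Omega$, and apply Theorem \ref{thm:cost} on $[t_0+\tau/4,t_0+\tau/2]$. By the energy estimate, the controlled solution $W$ has norm at most $e^{C/\tau^4}\|w_0\|_0$ in $L^2_tH^1_x$. Let $h_0$ be its trace on $\p\Omega$, extended by zero in time. It has zero flux and is supported in $\overline{\Gamma_0}$. Any solution $\theta$ of \eqref{adj}, extended by zero, is an admissible test function for $W$. We obtain
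\begin{equation}\label{h0}
\langle w_0,\theta(t_0)\rangle=\int_I\int_{\p\Omega}h_0\cdot(\p_n\theta-\pi n),\qquad\|h_0\|_{L^2}\le e^{C/\tau^4}\|w_0\|_0.
\end{equation}

\emph{Step 2: regularization.}
In the chart, mollify $h_0$ at scale $\eta$ in space and time. We mollify the components of the tangential part, and we mollify the normal component as a density, which keeps the flux equal to zero. The result $h$ has the required support and $C^r$ bounds. For any $C^1$ field $\Theta$,
\[
\Big|\iint(h_0-h)\cdot\Theta\Big|\le C\eta\|h_0\|_{L^2}\|\Theta\|_{C^1([t_0,t_0+3\tau/4]\times\p\Omega)}.
\]
By \eqref{dual}, \eqref{smooth} and \eqref{h0},
\[
|\langle w(t_1),\theta_1\rangle|\le C\eta\,\tau^{-c_2}e^{C/\tau^4}\|w_0\|_0\|\theta_1\|_{-3/4}.
\]
We conclude by duality, after increasing $C$.
\end{proof}

\section{Replacing a tangential control by a normal one}\label{sec:replace}

\subsection{Idea of the proof}
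By Proposition \ref{prop:wave}, the field $z_1+z_2$ is an approximate solution of the Navier--Stokes equations with tangential trace $-\gamma\alpha^2e$. It vanishes when $\alpha$ does. Adding it to a solution cancels a piece of the tangential datum and changes the final state very little.

For large solutions we cancel the pieces one at a time. Near $\bar y$ we need an error much smaller than $\eps$, while $z_1$ has amplitude larger than $\eps^{1/2}$. The error caused by $z_1$ at the linear level must then be treated separately. It oscillates in time, so its effect on the final state is smaller than any power of $1/k$.

\subsection{Solutions of arbitrary size}

\begin{proposition}\label{prop:transfer}
Let $y$ be a solution on $I$ whose boundary datum $h$ belongs to $C_c^\infty((t_0,t_1)\times\Gamma)$. For every $\eta>0$ there are $g\in C_c^\infty((t_0,t_1)\times\Gamma)$ and a solution $y'$ with boundary datum $gn$ such that
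\[
y'(t_0)=y(t_0),\qquad\|y'(t_1)-y(t_1)\|_{3/4}\le\eta.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:decomp}, $h_{\tan}=\gamma\sum_{j}\alpha_j^2e_j$, with amplitudes compactly supported in $(t_0,t_1)\times\Gamma$. By induction, it suffices to remove one summand $\gamma\alpha^2e$ from the tangential datum, with an arbitrarily small change of the final state. The constants in this proof may depend on $y$ and $\alpha$.

Write $y=\mathbf h+u$ with $u\in X$, and let $z=z_1+z_2$ be given by \eqref{defz}. The field $y'=y+z+r$ is a solution with datum $h+z|_{\p\Omega}$ and initial state $y(t_0)$ if $r\in X$ solves
\[
\p_tr+Ar+\B(y+z,r)+\tfrac12\B(r,r)=-f-\B(u,z),\qquad r(t_0)=0,
\]
where
\[
f=f_1+f_2+\B(z_1,z_2)+\tfrac12\B(z_2,z_2)+\B(\mathbf h,z).
\]
By Proposition \ref{prop:wave}, $|f|\le Ck^{3/2}e^{-k\rho/2}$ and $|z|\le Ck^{1/2}e^{-k\rho/2}$. Lemma \ref{lem:layer} then gives
\[
\|f\|_{-9/8}\le Ck^{-1/16},\qquad\|\B(z,w)\|_{-1}\le Ck^{-1/4}\|w\|_{3/4}.
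\]
The last bound shows that $\B(u,z)$ is small, and also that $b=y+z$ satisfies the hypothesis of Lemma \ref{lem:stab} with $K$ independent of $k$. For large $k$, the solution $r$ therefore exists and $\|r\|_X\le Ck^{-1/16}$.

The new tangential datum is $h_{\tan}-\gamma\alpha^2e$, and $y'(t_1)-y(t_1)=r(t_1)$.
\end{proof}

\subsection{Quantitative estimates near a trajectory}

\begin{proposition}\label{prop:step}
Let $m\in\mathbb N$. There exist $\beta,C_*>0$ such that the following holds on every interval $I\subset[0,T]$ of length $\tau$. Assume that
\begin{equation}\label{small}
\|y(t_0)-\bar y(t_0)\|_{3/4}\le\eps,\qquad0<\eps\le e^{-C_*/\tau^4}.
\end{equation}
Then there is $g\in C_c^\infty((t_0,t_1)\times\Gamma)$ such that the solution with datum $gn$ exists on $I$ and
\[
\|g\|_{C^m}\le\eps^{1/4},\qquad\sup_I\|y-\bar y\|_{L^4}\le\eps^{1/4},\qquad\|y(t_1)-\bar y(t_1)\|_{3/4}\le\eps^{1+\beta}.
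\]
\end{proposition}

\begin{proof}
\emph{Step 1: parameters.}
Put
\[
a=\frac1{16(m+1)},\qquad k=\eps^{-a},\qquad\text{so that}\quad\eps^{1/2}k\le1.
\]
Fix an integer $M$ with $k^{2-2M}\le\eps$, that is, $a(2M-2)\ge1$. Only norms $C^r$ with $r\le M+m+5$ will occur.

The exponent $\beta$ is chosen in Step 5. Once it is fixed, we take $C_*$ so large that \eqref{small} makes $\eps^{-\beta}$ larger than each of the finitely many constants, powers of $\tau^{-1}$ and factors $3e^{C/\tau^4}$ met below. We write $P\lesssim P'$ for $P\le\eps^{-c\beta}P'$, where $c$ depends only on $m$ and $N$, and not on $\beta$.

\emph{Step 2: the linear control and the waves.}
Apply Lemma \ref{lem:lin} with $w_0=y(t_0)-\bar y(t_0)$ and $\eta=\eps^{2\beta}$. Using also Lemma \ref{lem:stab} for $w-\mathbf h$, we get $h$ and $w$ with
\begin{equation}\label{west}
\|w(t_1)\|_{3/4}\le\tfrac13\eps^{1+\beta},\qquad\|h\|_{C^r}+\sup_I\|w\|_{L^4}\lesssim\eps.
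\end{equation}
Choose $\xi\in C_c^\infty(t_0,t_0+3\tau/4)$ equal to $1$ on the time support of $h$, with $\|\xi\|_{C^r}\lesssim1$. Lemma \ref{lem:decomp} provides amplitudes with $\|\alpha_j\|_{C^r}\lesssim\eps^{1/2}$.

Let $z_{1j},z_{2j},f_{1j},f_{2j}$ be the fields of Proposition \ref{prop:wave} for the $j$-th phase, the amplitude $\alpha_j$ and the wave number $jk$. Set $z_1=\sum_jz_{1j}$ and $z_2=\sum_jz_{2j}$. The trace of $w+z_1+z_2$ is purely normal, and we call it $gn$. Each derivative of a wave costs at most $k^2$, so
\begin{equation}\label{gest}
\|g\|_{C^m}\lesssim\eps^{1/2}k^{2m+1/2}\le\eps^{3/8}.
\end{equation}
We look for the solution in the form
\[
y=\bar y+w+z_1+z_2+r_1+r_2,\qquad r_1,r_2\in X,\qquad r_1(t_0)=r_2(t_0)=0.
\]

\emph{Step 3: the oscillating errors.}
Define $r_1$ by $\p_tr_1+Ar_1+\B(\bar y,r_1)=-f_{\rm osc}$, where
\[
f_{\rm osc}=\sum_jf_{1j}+\B(\bar y,z_1)+\sum_{i<j}\B(z_{1i},z_{1j}).
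\]
By Proposition \ref{prop:wave},
\[
|f_{\rm osc}|\lesssim\big(\eps^{1/2}k^{3/2}+\eps k^2\big)e^{-k\rho/2}\lesssim\eps^{1/2}k^{3/2}e^{-k\rho/2}.
\]
Lemmas \ref{lem:layer} and \ref{lem:stab} give
\begin{equation}\label{r1X}
\|r_1\|_X\lesssim\eps^{1/2}k^{-1/16}.
\end{equation}

The final value of $r_1$ is much smaller. By Proposition \ref{prop:wave}(3), $f_{\rm osc}$ is a finite sum of terms $e^{i\omega t}G(t,x)$. The frequency $\omega$ is one of the numbers $\pm\sigma j^2k^2$ or $\pm\sigma(j^2\pm i^2)k^2$ with $i<j$, so $|\omega|\ge k^2$. Each $G$ is compactly supported in time in $(t_0,t_0+3\tau/4)$, and $|\p_t^lG|\lesssim\eps^{1/2}k^2$ for $l\le M$. For a solution $\theta$ of \eqref{adj},
\[
\langle r_1(t_1),\theta_1\rangle=-\int_I\int_\Omega f_{\rm osc}\cdot\theta.
\]
We integrate by parts $M$ times in $t$ and use \eqref{smooth}. This yields
\begin{equation}\label{r1T}
\|r_1(t_1)\|_{3/4}\lesssim\eps^{1/2}k^{2-2M}\le\eps^{3/2}.
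\end{equation}

\emph{Step 4: the remaining errors.}
Put $u=w+z_2+r_1$. We have
\[
\tfrac12\B(z_1,z_1)=\sum_j(z_{1j}\cdot\nabla)z_{1j}+\sum_{i<j}\B(z_{1i},z_{1j}).
\]
The first sum is contained in $\sum_jf_{2j}$ and the second in $f_{\rm osc}$. Hence $y$ is a solution if
\[
\p_tr_2+Ar_2+\B(\bar y+z_1+u,r_2)+\tfrac12\B(r_2,r_2)=-f,
\]
where
\[
f=\sum_jf_{2j}+\B(\bar y,z_2)+\B(z_1,w+z_2)+\B(z_1,r_1)+\tfrac12\B(u,u).
\]
Proposition \ref{prop:wave}, \eqref{west} and \eqref{r1X} give, uniformly on $I$,
\begin{equation}\label{L4}
\|z_1\|_{L^4}\lesssim\eps^{1/2}k^{1/2},\qquad\|w+z_2\|_{L^4}\lesssim\eps,\qquad\|u\|_{L^4}\lesssim\eps^{1/2}k^{-1/16}.
\end{equation}
Together with Lemma \ref{lem:layer}, these bounds imply
\begin{align*}
\Big\|\sum_jf_{2j}+\B(\bar y,z_2)\Big\|_{-1}&\lesssim\eps k\cdot k^{-3/2},&
\|\B(z_1,w+z_2)\|_{-1}&\lesssim\eps^{3/2}k^{1/2},\\
\|\B(z_1,r_1)\|_{-1}&\lesssim\eps^{1/2}k^{-1/4}\cdot\eps^{1/2}k^{-1/16},&
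\|\B(u,u)\|_{-1}&\lesssim\eps k^{-1/8}.
\end{align*}
Since $\eps^{1/2}k\le1$, we get $\sup_I\|f\|_{-1}\lesssim\eps k^{-1/8}=\eps^{1+a/8}$.

\emph{Step 5: conclusion.}
Let $c$ be the largest exponent hidden in the bounds above, and choose $\beta$ with $(c+3)\beta\le a/8$. By \eqref{L4}, $\|z_1+u\|_{L^4}\le1$. So Lemma \ref{lem:stab} applies with a constant $K$ depending only on $\bar y$. It gives $r_2$, with
\[
\|r_2\|_X\le C_K\,T^{1/32}\,C\,\eps^{1+3\beta}\le\tfrac13\eps^{1+\beta}.
\]
By \eqref{r1T}, we also have $\|r_1(t_1)\|_{3/4}\le\frac13\eps^{1+\beta}$. The waves vanish at $t_1$, so
\[
y(t_1)-\bar y(t_1)=w(t_1)+r_1(t_1)+r_2(t_1),
\]
and the last estimate of the proposition follows from \eqref{west}. The first two follow from \eqref{gest} and \eqref{L4}.
\end{proof}

\section{Small-time controllability of the Navier--Stokes system}\label{sec:proofs}

\subsection{Local exact controllability}
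Since $\|\cdot\|_{3/4}\le C\|\cdot\|_{H^1}$ on $V$, the Main Theorem is contained in the following statement.

\begin{theorem}\label{thm:local}
The Main Theorem holds for $y_0\in V_{3/4}$, with $\|\cdot\|_{3/4}$ in place of $\|\cdot\|_{H^1}$.
\end{theorem}

\begin{proof}
Take $\beta$ and $C_*$ from Proposition \ref{prop:step}, and set
\[
q=(1+\beta)^{-1/4},\qquad\tau_j=(1-q)q^jT,\qquad\delta=e^{-C_*/\tau_0^4}.
\]
Split $[0,T)$ into consecutive intervals $I_j$ of lengths $\tau_j$, $j\ge0$. Let $\eps_0=\|y_0-\bar y(0)\|_{3/4}\le\delta$. If $\eps_0=0$, we take $g=0$. Otherwise, put $\eps_j=\eps_0^{(1+\beta)^j}$. Since $\tau_j^{-4}=(1+\beta)^j\tau_0^{-4}$, we have
\[
\eps_j\le e^{-C_*/\tau_j^4}\qquad\text{for all }j.
\]
By induction, Proposition \ref{prop:step} applies on $I_j$ with $\eps=\eps_j$.

The controls obtained are compactly supported in the interiors of the $I_j$, and their $C^m$ norms are at most $\eps_j^{1/4}$, which tends to zero. They therefore define a control $g\in C^m([0,T]\times\p\Omega)$, smooth for $t<T$, with $\|g\|_{C^m}\le C\eps_0^{1/4}$. Finally, $\|y-\bar y\|_{L^4}\le\eps_j^{1/4}$ on $I_j$. Hence $y(t)\to\bar y(T)$ in $L^4$ as $t\to T$.
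\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:channel}]
Apart from Step 1 of Lemma \ref{lem:lin}, all our arguments apply to the channel as written. The phases are $\pm x_1$ on arcs of the upper wall, and in Step 2 of that lemma we mollify by convolution on $\R\times\T$. The control $h_0$ of \eqref{h0} is constructed in Appendix \ref{app}.
\end{proof}

\subsection{Global null controllability}

\begin{proof}[Proof of Theorem \ref{thm:global}]
We first approach zero using all the components of the boundary velocity. To do so we flush the domain with a fast uniform flow, as in Coron's return method \cite{Cor}. We then pass to normal controls.

\emph{Step 1: smoothing and extension.}
Take $g=0$ and a Leray solution satisfying the strong energy inequality. Such a solution is smooth on $\overline\Omega$ at almost every time \cite{Sohr}. Fix such a time $t_0<T/4$. To simplify the notation, we move the origin of time to $t_0$, and write $T'=T-t_0$.

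The state is now smooth, divergence free and zero on $\p\Omega$. It therefore has a smooth stream function or vector potential. Extending the potential, we obtain a divergence-free extension in $C_c^\infty(\R^N)$. Let $v$ be the corresponding solution of the Navier--Stokes equations in $\R^N$. It belongs to $C^\infty([0,3\tau];H^r(\R^N))$ for all $r$, for some $\tau>0$ with $3\tau<T'$. Let $\delta$ be the threshold of Theorem \ref{thm:local} for $\bar y=0$ and the time $T'-3\tau$.

\emph{Step 2: flushing.}
Let $\mathbf x(t)$ be a smooth curve in $\R^N$, equal to $0$ near $t=0$ and to a fixed vector $\mathbf x_\infty$ on $[\tau,3\tau]$. Then
\[
Y(t,x)=\dot{\mathbf x}(t)+v\big(t,x-\mathbf x(t)\big)
\]
solves the Navier--Stokes equations, with an additional pressure $-\ddot{\mathbf x}\cdot x$. The field $v$ and its derivatives vanish at infinity, uniformly in time. So $Y\to0$ in $C^2([\tau,3\tau]\times\overline\Omega)$ as $|\mathbf x_\infty|\to\infty$.

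Fix a smooth cutoff $\zeta$, equal to $1$ on $[0,\tau]$ and to $0$ on $[2\tau,3\tau]$. For $0<\eta<\tau/2$, let $s_\eta$ be smooth and nondecreasing, with $s_\eta=0$ on $[0,\eta]$, $s_\eta(t)=t$ for $t\ge2\eta$, and $s_\eta'\le3$. Put
\[
\widetilde Y(t)=\zeta(t)\,Y(s_\eta(t)).
\]
Its trace $h$ on $\p\Omega$ is smooth, has zero flux, and is compactly supported in $(0,3\tau)$. We seek the solution with datum $h$ in the form $\widetilde Y+r$, with $r(0)=0$.

On $[\tau,3\tau]$, the field $\widetilde Y$ does not depend on $\eta$, and both it and its residual in the equations tend to zero as $|\mathbf x_\infty|\to\infty$. By Lemma \ref{lem:stab}, we can fix $\mathbf x$ and $\delta'>0$ such that $\|r(\tau)\|_{3/4}\le\delta'$ implies that $r$ exists up to $3\tau$, with $\|r(3\tau)\|_{3/4}\le\delta/2$.

On $[0,\tau]$, the field $\widetilde Y$ is bounded uniformly in $\eta$. Modulo a gradient, its residual is bounded uniformly in $\eta$ and supported in $[0,2\eta]$. So the residual tends to zero in $L^{32}(0,\tau;V_{-9/8})$. For small $\eta$, Lemma \ref{lem:stab} shows that $r$ exists on $[0,\tau]$ and that $\|r(\tau)\|_{3/4}\le\delta'$. The datum $h$ thus steers the state to $r(3\tau)$, whose norm is at most $\delta/2$.

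\emph{Step 3: normal controls.}
By Proposition \ref{prop:transfer} with $\Gamma=\p\Omega$, a smooth normal control, compactly supported in $(0,3\tau)$, steers the same initial state to a state of norm at most $\delta$ in $V_{3/4}$. Theorem \ref{thm:local} then brings it to zero at time $T'$. The control built in the proof of that theorem vanishes near its initial time, so the concatenated control is of class $C^m$.
\end{proof}

\appendix
\section{The linear estimate in the channel}\label{app}

Let $\Omega=\T\times(0,1)$, $\bar y=0$ and $t_0=0$. We construct $h_0$ satisfying \eqref{h0} and supported in $[\tau/4,\tau/2]\times\T\times\{1\}$. We use the null controllability of the heat equation on $(0,2)$, with Dirichlet conditions and a control supported in $(1,2)$. Its cost in time $\tau/4$ is at most $e^{C/\tau}$; see \cite{FZ}.

Let the Stokes system evolve freely until time $\tau/4$. The Fourier modes in $x_1$ decouple. By the energy estimate and the smoothing effect, the mode $w_\ell$ satisfies
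\[
\|w_\ell(\tau/4)\|_{H^1}\le C\tau^{-1/2}e^{-\ell^2\tau/8}\|w_\ell(0)\|_{L^2},\qquad\ell\in\Z.
\]

The mode $\ell=0$ has the form $(U(x_2),0)$. We extend $U$ by zero to $(0,2)$, steer it to zero by the heat equation, and restrict the solution to $(0,1)$.

For $\ell\ne0$, write $w_\ell(\tau/4)=\nabla^\perp(\psi_\ell(x_2)e^{i\ell x_1})$, with $\psi_\ell(0)=\psi_\ell'(0)=0$. Extend the vorticity $\omega_\ell=\psi_\ell''-\ell^2\psi_\ell$ by zero to $(0,2)$. Steer it to zero by the heat equation, and multiply the solution by $e^{-\ell^2(t-\tau/4)}$. On $(0,1)$, the resulting function satisfies $\p_t\omega_\ell=\omega_\ell''-\ell^2\omega_\ell$. Define
\[
\psi_\ell(t,x_2)=\int_0^{x_2}\frac{\sinh\ell(x_2-s)}{\ell}\,\omega_\ell(t,s)\,ds,\qquad W_\ell=\nabla^\perp\big(\psi_\ell e^{i\ell x_1}\big).
\]
The curl of $(\p_t-\Delta)W_\ell$ vanishes and $\ell\ne0$, so $W_\ell$ solves the Stokes system with a periodic pressure. It vanishes on the lower wall, equals $w_\ell$ at time $\tau/4$, and is zero at time $\tau/2$. Moreover,
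\[
\|W_\ell(t)\|_{H^1}\le Ce^{2|\ell|}\|\omega_\ell(t)\|_{L^2(0,1)}.
\]

Since $e^{2|\ell|-\ell^2\tau/8}\le e^{8/\tau}$, the real part $W$ of the sum of all modes has norm at most $e^{C/\tau}\|w(0)\|_{L^2}$ in $L^2(\tau/4,\tau/2;H^1)$. Its trace $h_0$ on the upper wall has zero flux. Testing the equation of $W$ against a solution of \eqref{adj} gives \eqref{h0}.

\end{document}
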